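\documentclass[reqno, 10pt]{amsart}

\usepackage{amsfonts,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\no}{\noindent}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Moment conditions for interface tightness]{Sharp moment conditions for interface tightness and blocking measures in one-dimensional exclusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the exclusion process on $\ZZ$ whose kernel $p(\cdot)$ has positive mean, started from density $\rho$ on the left and density $\lambda>\rho$ on the right. We prove that the interface between the two phases is tight if and only if $p(\cdot)$ has finite second moment, with one exception: for the Heaviside configuration only the jumps to the left need a second moment. This last condition is therefore necessary and sufficient for the existence of a stationary blocking measure. For finite variance kernels with power tails we also find the order of the tail of the interface size.
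\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The one-dimensional exclusion process is the Markov process on $\{0,1\}^{\ZZ}$ with generator
$$
\LL f(\eta)=\sum_{x,y}p(y-x)\,\eta(x)(1-\eta(y))\,[f(\eta^{x,y})-f(\eta)],
$$
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged and $p(\cdot)$ is a probability on $\ZZ\setminus\{0\}$. We always assume that
$$
\sum_z|z|p(z)<\infty,\qquad m:=\sum_z z\,p(z)>0,
$$
and that $p(\cdot)$ is irreducible, in the weak sense that the corresponding random walk can get from $0$ to $1$.

For $0\le u\le1$ the Bernoulli product measure $\nu_u$ is stationary and carries the flux $F(u)=mu(1-u)$. On large scales, small perturbations of the density $u$ travel at the characteristic speed $c(u)=m(1-2u)$. A profile with density $\rho$ on the left and $\lambda>\rho$ on the right is a shock, which travels at speed $v=m(1-\rho-\lambda)$. See \cite{L} and \cite{R} for background. We study the microscopic width of this shock.

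Fix $0\le\rho<\lambda\le1$. Let $(U_x)_{x\in\ZZ}$ be independent and uniform on $[0,1)$, conditioned on $\rho\le U_0<\lambda$. Put $\eta^u_0(x)=\mathbf 1_{U_x<u}$ and
$$
\eta_0(x)=\left\{\begin{array}{ll}\eta_0^\rho(x),&\textrm{if }x\le0,\\ \eta_0^\lambda(x),&\textrm{if }x\ge1.\end{array}\right.
$$
Let the three configurations evolve under the basic coupling, which is recalled below, so that $\eta^\rho_t\le\eta_t\le\eta^\lambda_t$. Define
$$
l_t=\inf\{x:\eta_t(x)\ne\eta^\rho_t(x)\}\qquad\textrm{and}\qquad r_t=\sup\{x:\eta_t(x)\ne\eta^\lambda_t(x)\}.
$$
These are finite by Lemma \ref{speed}. The possibly empty interval $[l_t,r_t]$ is the \emph{interface}, and we call it \emph{tight} if the variables $(r_t-l_t)^+$, $t\ge0$, are tight. The conditioning on $U_0$ is a convenience. It has no effect on tightness, since up to a translation it replaces the initial law by an equivalent one.

When $(\rho,\lambda)=(0,1)$, $\eta_0$ is the Heaviside configuration, $l_t$ is the leftmost particle and $r_t$ is the rightmost hole. Tightness is then equivalent to the existence of a stationary \emph{blocking measure}, that is, a stationary measure carried by configurations which are empty far to the left and full far to the right.

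The notion of interface tightness is due to Cox and Durrett \cite{CD}. They proved it for voter models with a third moment and expected it to be common in one dimension. Belhaouari, Mountford and Valle \cite{BMV} showed that for the voter model a second moment suffices and no lower moment does. Sturm and Swart \cite{SS} gave a proof of sufficiency without duality, which Sun, Swart and Yu \cite{SSY} adapted to biased voter models.

For the exclusion process the corresponding question goes back to Liggett's problem of deciding which kernels have stationary blocking measures, see \cite[Chapter VIII]{L} and \cite{FLS}. Bramson and Mountford \cite{BM} proved that these exist for finite range kernels. Bramson, Liggett and Mountford \cite{BLM} proved that they do not exist if $\sum_{z<0}z^2p(z)=\infty$. For kernels that are monotone on each half-line, they also obtained existence from slightly more than a third moment on the left, or from a second moment on the left when $p(z)\ge p(-z)$ for all $z>0$. For other densities, the microscopic structure of the shock was found in the nearest neighbour case by Ferrari, Kipnis and Saada \cite{FKS}, Ferrari \cite{F}, and Derrida, Janowsky, Lebowitz and Speer \cite{DJLS}. Their arguments use the fact that particles cannot jump over each other. Rezakhanlou \cite{R} treats finite range kernels on the hydrodynamic scale.

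We determine the kernels that give a tight interface, for every pair of densities. Put
$$
V(w)=\sum_{|z|\ge w}z^2p(z),\qquad V^-(w)=\sum_{z\le-w}z^2p(z).
$$

\begin{thm}\label{thm1}
If $\sum_z z^2p(z)<\infty$, the interface is tight for all $0\le\rho<\lambda\le1$. More precisely, for every $\gamma>0$ there is a constant $C$ such that
$$
\sup_{t\ge0}\PP(r_t-l_t\ge w)\le C\,V(w/C)+Cw^{-\gamma},\qquad w\ge1 .
$$
\end{thm}

The term $V$ in this bound cannot be avoided.

\begin{thm}\label{thm2}
If $(\rho,\lambda)\ne(0,1)$, there is $c_0>0$ such that for all large $w$
$$
\sup_{t\ge0}\PP(r_t-l_t\ge w)\ge c_0\min\{1,V(4w)\}.
$$
In particular the interface is not tight if $\sum_zz^2p(z)=\infty$. If $(\rho,\lambda)=(0,1)$, the same bound holds with $V^-$ in place of $V$.
\end{thm}

The one case left undecided is settled by our last theorem.

\begin{thm}\label{thm3}
If $\sum_{z<0}z^2p(z)<\infty$, there is a stationary blocking measure, and the interface is tight for $(\rho,\lambda)=(0,1)$.
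\end{thm}

\begin{remark}
If $\sum_{|z|\ge w}p(z)$ is of order $w^{-\alpha}$ with $\alpha>2$ and $(\rho,\lambda)\ne(0,1)$, the supremum in Theorems \ref{thm1} and \ref{thm2} is of exact order $w^{2-\alpha}$. The voter model behaves differently: outside the nearest neighbour case, its equilibrium interface has infinite mean however light the tails of the kernel are \cite{CD,BMSV}.
\end{remark}

\begin{remark}
Suppose that the random walk can reach every site. By \cite{BLM}, the extremal stationary measures are then either the $\nu_u$ alone, or the $\nu_u$ together with the translates of one further measure. Theorem \ref{thm3} shows that the second alternative holds, with a blocking measure, whenever $\sum_{z<0}z^2p(z)<\infty$. Its proof does not use \cite{BM} or \cite{BLM}.
\end{remark}

We work with the Harris construction. For each ordered pair $(x,y)$ take an independent Poisson process of rate $p(y-x)$. Its points are called \emph{marks} $(x,y)$, of length $|y-x|$. At such a mark the values at $x$ and $y$ are exchanged if $\eta(x)>\eta(y)$. In the basic coupling all configurations use the same marks, which are independent of the initial data. This coupling preserves order. We shall also use the \emph{symmetry} $\eta(x)\mapsto1-\eta(-x)$, which preserves the dynamics and sends $\nu_u$ to $\nu_{1-u}$.

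A \emph{discrepancy} of a coupled pair $(\eta,\zeta)$ is a site where the two differ. It is positive if $\eta>\zeta$ there, and negative otherwise. Discrepancies move along marks and are never created. A mark that joins two of opposite signs destroys both. We give each discrepancy a \emph{tag}, and agree that a mark joining two discrepancies of the same sign exchanges their tags.

The discrepancies of $(\eta_t,\eta^\rho_t)$ are called \emph{second class} particles, and those of $(\eta_t^\lambda,\eta_t)$ \emph{third class} particles. Let $G_t(x)$ be the number of second class particles in $(-\infty,x]$ minus the number of third class particles in $(x,\infty)$. Then
\begin{equation}\label{G}
G_t(x)-G_t(x-1)=\eta_t^\lambda(x)-\eta_t^\rho(x),\qquad G_t(0)=G_0(0)-Q^\lambda_t+Q^\rho_t,
\end{equation}
where $Q^u_t$ is the net number of particles of $\eta^u$ that have passed from $(-\infty,0]$ to $(0,\infty)$. The \emph{centre} of the interface is $X_t=\min\{x:G_t(x)\ge0\}$. Let $N_t$ be the number of second class particles in $(-\infty,X_t]$, which is also the number of third class particles in $(X_t,\infty)$. We call these particles \emph{misplaced}. Observe that
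\begin{equation}\label{centre}
r_t=X_t<l_t\ \textrm{ if }N_t=0,\qquad l_t\le X_t<r_t\ \textrm{ if }N_t>0 .
\end{equation}

\medskip

We now describe the proof of Theorem \ref{thm1}. We show that if at most $\delta_0L$ particles of each class are misplaced, all within distance $L$ of the centre, then after a time of order $L$ both bounds can be halved. Apart from very small errors, this step fails only if a jump of length comparable to $L$ occurs nearby. The second moment makes the probabilities of these failures summable over dyadic $L$.

To isolate the long jumps we truncate the kernel. Assume that $p(\cdot)$ has finite second moment, and fix $\tau\in(0,1)$ and an integer $k\ge2$. For a large scale $L$ put
$$
\ell=\frac Lk,\qquad\theta=\frac{\log L}{4\ell},\qquad K=\lfloor L^{1/8}\rfloor,\qquad M=4\Big(1+e^2\sum_z|z|p(z)\Big),\qquad R=\frac{2ML}{\tau}.
$$
The \emph{truncated dynamics} ignores the marks longer than $\ell$, so its rates are $q(z)=p(z)\mathbf 1_{|z|\le\ell}$. A quantity is \emph{negligible} if, for every $\gamma$, it is $O(L^{-\gamma})$ as $L\to\infty$ once $k$ is large enough. Here $k$ and the implicit constant may depend on $\gamma$, $p(\cdot)$, $\tau$ and the other fixed parameters, but not on the times or initial laws considered. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Constants $C$ do not depend on $L$ and may change from line to line.

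The main estimate says that a sparse perturbation of equilibrium is carried away at the characteristic speed and leaves no particle behind. The perturbation may depend on the equilibrium configuration in an arbitrary way.

\begin{prop}\label{prop1}
Let $0\le\rho<1$ and $\eps>0$. There is $\delta>0$, depending only on $p(\cdot),\rho,\eps$ and $\tau$, with the following property. Let $\tau L\le T\le L/\tau$, and let $\xi_0\le\eta_0$ be random configurations that agree on $(-\infty,0)$, with $\xi_0$ of law $\nu_\rho$. Under the truncated dynamics, w.o.p.\ either
$$
\eta_T=\xi_T\ \textrm{ on }(-\infty,(c(\rho)-\eps)T]\qquad\textrm{or}\qquad\sum_{x\le MT}(\eta_T(x)-\xi_T(x))>\delta L .
$$
\end{prop}

Since $c(\lambda)<v<c(\rho)$, this drives the misplaced particles back to the centre, provided that there are few of them. To see that few new ones appear we count inversions, as was done for the voter model in \cite{CD,BMV,SS}.

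\begin{prop}\label{prop2}
Let $\eps>0$ and $T\le L/\tau$. Let $\zeta_0\le\eta_0\le\zeta_0'$, with $\eta_0=\zeta_0$ on $(-\infty,0]$ and $\eta_0=\zeta_0'$ on $(0,\infty)$. Under the truncated dynamics, w.o.p.\ there are at most $\eps L^2$ pairs $x<y$ with $\eta_T(x)>\zeta_T(x)$ and $\eta_T(y)<\zeta'_T(y)$.
\end{prop}

Several of our tools come from earlier work. The coupling with second and third class particles is that of \cite{FKS,F}. The idea that opposite discrepancies cannot cross often without being destroyed is from \cite{BM}, and was developed for long jumps in \cite{MRS}. The one-block estimate is from \cite{GPV}, entropy inequalities with boundary terms are used as in Fritz \cite{Fr}, and the smoothed count of inversions is an interaction functional in the spirit of Bony \cite{Bo}. The main new step is Lemma \ref{flux}, which shows that relative entropy itself flows at the characteristic speed.

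Propositions \ref{prop1} and \ref{prop2} are proved in Sections \ref{sec:p1} and \ref{sec:p2}, and the three theorems in Sections \ref{sec:t1}, \ref{sec:t2} and \ref{sec:t3}. Section \ref{sec:t3} is independent of Sections \ref{sec:p1}--\ref{sec:t2}. The appendix collects the general facts about the exclusion process that we need.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Proposition \ref{prop1}}\label{sec:p1}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section and the next the dynamics is the truncated one. We shall put a packet of test particles just to the left of the origin. We show that the whole packet advances at almost the speed $c(\rho)$, and then that no discrepancy can pass through it.

\begin{lemma}\label{packet}
Let $0\le\rho<u<1$, $\eps>0$ and $\tau L\le T\le L/\tau$. Let $\zeta_0$ have a product law, with density $u$ on a subset of $[0,T]$ and density $\rho$ elsewhere. Then
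$$
\sum_{x\le(c(u)-\eps)T}\big(\EE\zeta_T(x)-\rho\big)\quad\textrm{is negligible.}
$$
\end{lemma}

Put $\rho_*=\exp(-\log^2L)$. We prove the lemma uniformly for $\rho_*\le\rho<u$. This also gives the case $\rho=0$: for $x\ge-MT$ we dominate $\zeta$ by the process with $\rho=\rho_*$, and for $x<-MT$ we use Lemma \ref{speed}. For large $L$ we have $1-\rho\ge\rho_*$ as well. Put $\Gamma=2+\log(1/\rho_*)$.

Let $\mu_t$ be the law of $\zeta_t$. It is stochastically smaller than $\nu_u$. We use Lemma \ref{entropy} and the notation introduced before it, with $\Lambda=(-\infty,x]$, and write $H_x,D_x,\Phi_x,d_x$. Let $h_x=H_x-H_{x-1}$. By the chain rule for entropy and Jensen's inequality, the quantity $S$ attached to a site $z>x$ is at most $h_z$, with equality if $z=x+1$. Hence
\begin{equation}\label{crude}
\Phi_x(y,z)\le\big(q(z-y)+q(y-z)\big)h_z,\qquad y\le x<z .
\end{equation}
This bound suffices for long jumps. For short jumps we need the sign of the entropy flux, which we find by symmetrizing the law near $x$. The next lemma bounds the error made in doing so.

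\begin{lemma}\label{lip}
{\bf (a)} If $b>0$, $a\ge0$ and $0\le a'\le b/\rho_*$, then
$$
\sqrt{\kappa(a',b)}\le\sqrt{\kappa(a,b)}+\Gamma\,|\sqrt a-\sqrt{a'}| .
$$
{\bf (b)} As functions of the law, $\sqrt{S_0}$, $\sqrt{S_1}$ and $\sqrt S$ are $2\Gamma$-Lipschitz for the Hellinger distance.
\end{lemma}

\no\textbf{Proof:} (a) By homogeneity we may take $b=1$. We have $\kappa(t^2,1)\ge(t-1)^2$, so the derivative of $t\mapsto\sqrt{\kappa(t^2,1)}$ is at most $2t|\log t|/|t-1|\le2+2\log^+t$ in absolute value. This is at most $\Gamma$ for $t^2\le1/\rho_*$, and for larger $t$ the function is increasing.

(b) For $i=0,1$ let $f_i^2$ be the density, as a function of the configuration on $\Lambda$, of the law restricted to $\{\eta(z)=i\}$. Write $(f_0,f_1)=(r\cos\phi,r\sin\phi)$. Then $\sqrt{S_0}$ is the $L^2$ norm of $r\sqrt{\kappa(\sin^2\phi,\rho)}$ over $\{\eta(y)=0\}$. By (a), the function $t\mapsto\sqrt{\kappa(t^2,\rho)}$ is $\Gamma$-Lipschitz on $[0,1]$. It vanishes at $\sqrt\rho$, so it is also bounded by $\Gamma$. Thus $r\sqrt{\kappa(\sin^2\phi,\rho)}$ is $\sqrt2\,\Gamma$-Lipschitz in $(f_0,f_1)$. The same holds for $r\sqrt{\kappa(\cos^2\phi,1-\rho)}$, which gives $\sqrt{S_1}$. Finally $\sqrt S$ is the $L^2$ norm of the vector formed by these two functions. $\square$

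\medskip

Fix a small $\eps>0$, and choose $K_0$ with $e^2\sum_{|z|>K_0}|z|p(z)\le\eps/2$. Let $\Delta_x$ be the maximum of $d_{x+2K}(\sigma)$ over the permutations $\sigma$ of $(x-K,x+K]$.

\begin{lemma}\label{flux}
There is $c_1$, depending only on $p(\cdot)$, such that for large $L$ and all $x$ and $t$
$$
\sum_{y\le x<z\le y+K_0}\Phi_x(y,z)\le-(c(u)-c_1\eps)\,h_{x+1}+C\Gamma^2\Delta_x^2+C\Gamma e^{-\eps^2K/2}.
$$
\end{lemma}

\no\textbf{Proof:} Let $\bar\mu$ be the average of the images of $\mu_t$ under the permutations of $(x-K,x+K]$. On $(-\infty,x+K]$ its Hellinger distance from $\mu_t$ is at most $\Delta_x$. Let $\bar S_0,\bar S_1,\bar S$ be the values of $S_0,S_1,S$ for $\bar\mu$. By symmetry they are the same for all $y\in(x-K,x]$ and $z\in(x,x+K]$.

For such $y$ and $z$ we have $\EE(\sqrt{\pi_{10}}-\sqrt{\pi_{01}})^2\le\Delta_x^2$. Also $\pi_{01}\le\hat\pi_{01}/\rho_*$ and $S_0=\EE\kappa(\pi_{01},\hat\pi_{01})$. So Lemma \ref{lip} gives
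$$
\sqrt{S_1}\le\sqrt{\bar S_1}+2\Gamma\Delta_x,\qquad
\sqrt{\EE\kappa(\pi_{10},\hat\pi_{01})}\ge\sqrt{S_0}-\Gamma\Delta_x\ge\sqrt{\bar S_0}-3\Gamma\Delta_x,
$$
and the same inequalities hold with the indices $0$ and $1$ exchanged. We square them, using $2ab\le\eps a^2+b^2/\eps$ and $\bar S_0,\bar S_1\le\bar S$. This yields
$$
\Phi_x(y,z)\le-\big(q(z-y)-q(y-z)\big)(\bar S_0-\bar S_1)+\big(q(z-y)+q(y-z)\big)\big(2\eps\bar S+C\Gamma^2\Delta_x^2\big).
$$
There are $n$ pairs $y\le x<z$ with $z-y=n$. The sum in the statement is therefore at most
\begin{equation}\label{sumflux}
-m_0(\bar S_0-\bar S_1)+2\eps\bar S\sum_z|z|p(z)+C\Gamma^2\Delta_x^2,
\end{equation}
where $m_0=\sum_{|z|\le K_0}zp(z)$ is positive and within $\eps$ of $m$.

We now bound $\bar S_0-\bar S_1$ from below. Let $\eta^-$ and $\eta^+$ be the averages of the configuration over $(x-K,x]$ and $(x,x+K]$. Under $\bar\mu$ the variable $b$ is the conditional mean of $\eta^+$, and it is a symmetric function of the coordinates in $(x-K,x]$. Hence
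$$
\bar S_0-\bar S_1=\EE_{\bar\mu}\big[\kappa(b,\rho)-\eta(y)s(b)\big]=\EE_{\bar\mu}\big[\kappa(b,\rho)-\eta^-s(b)\big].
$$
The functions $\kappa(\cdot,\rho)$ and $s$ vanish at $\rho$ together with their first derivatives. Their second derivatives at $t$ are $1/t$ and $1/(t(1-t))$. It follows that
$$
\kappa(b,\rho)\ge(1-\max(b,\rho))\,s(b).
$$
Since $\bar\mu$ is stochastically smaller than $\nu_u$, each of $\eta^\pm$ exceeds $u+\eps/2$ with probability at most $e^{-\eps^2K/2}$. By Jensen's inequality this also bounds $\EE_{\bar\mu}(b-u-\eps/2)^+$. So $\max(b,\eta^-)\le u+\eps$ outside an event of probability $Ce^{-\eps^2K/2}$. As $s\le\Gamma$, we obtain
$$
\bar S_0-\bar S_1\ge(1-2u-2\eps)\bar S-C\Gamma e^{-\eps^2K/2}.
$$
Finally $|\bar S-h_{x+1}|\le\eps h_{x+1}+C\Gamma^2\Delta_x^2$ by Lemma \ref{lip}(b). Inserting the last two bounds in (\ref{sumflux}) proves the lemma. $\square$

\bigskip

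\no\textbf{Proof of Lemma \ref{packet}:} Put $\Psi_\theta(t)=\sum_xe^{-\theta x}H_x(t)$. Lemma \ref{entropy} allows us to differentiate this sum term by term. At time $0$ we have $H_x=0$ for $x<0$ and $H_x\le\Gamma(T+1)$ for all $x$, so $\Psi_{2\theta}(0)\le\Psi_\theta(0)\le L^3$. For $n\ge1$,
\begin{equation}\label{tele}
\sum_xe^{-\theta x}\sum_{z=x+1}^{x+n}h_z=(e^{\theta n}-1)\Psi_\theta .
\end{equation}
Combining this identity for $2\theta$ with (\ref{crude}) and (\ref{expmom}) gives $\Psi_{2\theta}'\le\theta M\Psi_{2\theta}$. Thus
\begin{equation}\label{far}
\sum_{x<-4MT}e^{-\theta x}h_{x+1}\le Ce^{-4\theta MT}\Psi_{2\theta}(t)\le CL^3e^{-3\theta MT},\qquad t\le T .
\end{equation}

Next we show that the terms $\Delta_x^2$ are dominated by the dissipation. By Lemma \ref{perm},
$$
\Delta_x^2\le CK^4\sum_{y,z\in(x-2K,x+2K]}q(z-y)\,d_{x+2K}(y,z)^2 .
$$
A given pair $(y,z)$ appears here for at most $4K$ values of $x$, all within $2K$ of $y$. Moreover $d_x(y,z)$ increases with $x$, so that
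$$
e^{-\theta(y+4K)}d_{y+4K}(y,z)^2\le\theta\sum_{x\ge y+4K}e^{-\theta x}d_x(y,z)^2 .
$$
Since $\theta K\le1$, we conclude that $\sum_xe^{-\theta x}\Delta_x^2\le CK^5\theta\sum_xe^{-\theta x}D_x$. Note that $\Gamma^2K^5\theta\to0$.

We can now estimate $\Psi'_\theta$. For $z-y>K_0$ we use (\ref{crude}). By (\ref{tele}) and (\ref{expmom}) these pairs contribute at most $\eps\theta\Psi_\theta$. For $z-y\le K_0$ we use Lemma \ref{flux} when $x\ge-4MT$, and (\ref{crude}) and (\ref{far}) when $x<-4MT$. The weighted sum over $x\ge-4MT$ of the last term in Lemma \ref{flux} is at most $e^{-3\theta MT}$ for large $L$, because $\theta T=O(\log L)$. Altogether, with $c_2$ depending only on $p(\cdot)$,
$$
\Psi_\theta'(t)\le-\theta(c(u)-c_2\eps)\Psi_\theta(t)+CL^3e^{-3\theta MT},\qquad t\le T .
$$
As $|c(u)-c_2\eps|\le M$, Gronwall's lemma gives
$$
H_x(T)\le e^{\theta x}\Psi_\theta(T)\le CL^4\exp\{\theta(x-(c(u)-c_2\eps)T)\}.
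$$
By Pinsker's inequality $\EE\zeta_T(x)-\rho\le\sqrt{H_x(T)}$. The sum over $x\le(c(u)-c_2\eps-\eps)T$ is then at most $CL^3e^{-\theta\eps T/2}$. This is negligible, since $\theta T\ge(k\tau/4)\log L$. As $\eps$ was arbitrary, the lemma follows. $\square$

\bigskip

A \emph{crossing} of a positive discrepancy is a change in the order of its tag and the tag of a negative discrepancy, at a mark that both survive.

\begin{lemma}\label{cross}
Let $\delta>0$ and $T\le L/\tau$. For any two initial configurations and any given positive discrepancy between them, w.o.p.\ its tag makes fewer than $\delta L$ crossings up to time $T$.
\end{lemma}

\no\textbf{Proof:} Marks of displacement $z$ with an endpoint at the tag occur at rate $2q(z)$, and each causes at most $|z|$ crossings. Those with the tag strictly between their endpoints occur at rate at most $|z|q(z)$, and each causes at most two. So the number $Z$ of crossings due to marks longer than $K_1$ satisfies
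$$
\EE e^{\theta Z}\le\exp\Big\{5\theta T\sum_{|z|>K_1}|z|q(z)e^{\theta|z|}\Big\}\le e^{\theta\delta L/4}
$$
for a suitable fixed $K_1$, by (\ref{expmom}). Hence $Z<\delta L/2$ w.o.p.

The remaining crossings occur when a negative discrepancy is within distance $K_1$ of the tag. We claim that from any such state the tag is destroyed within one unit of time with probability at least some $c_3>0$, which depends only on $p(\cdot)$ and $K_1$.

By irreducibility there is a self-avoiding path of bounded length from one of the two sites to the other, with steps in a fixed finite subset of the support of $p(\cdot)$. After shortening it we may assume that one end is the tag, the other end is a negative discrepancy, and no interior site is a negative discrepancy. Each interior site is then empty in both configurations, a positive discrepancy, or full in both. A bounded number of marks along the interior of the path sorts these three kinds into the order just listed. Further marks carry the discrepancy at the start forward over the empty sites, and the discrepancy at the end backward over the full sites. They also carry our tag over the positive discrepancies, by exchange of tags. One last mark destroys the two discrepancies. With probability bounded below, these are exactly the marks that touch the path during one unit of time. This proves the claim.

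Let $\sigma_1$ be the first time that a negative discrepancy is within distance $K_1$ of the tag, and $\sigma_{i+1}$ the first such time after $\sigma_i+1$. By the claim, w.o.p.\ at most $\sqrt L$ of these times are finite. The remaining crossings all take place in the intervals $[\sigma_i,\sigma_i+1]$, at a bounded rate and a bounded number at a time. So w.o.p.\ there are fewer than $\delta L/2$ of them. $\square$

\bigskip

\no\textbf{Proof of Proposition \ref{prop1}:} We may assume that $\eps<1$. Choose $u\in(\rho,1)$ with $c(u)\ge c(\rho)-\eps/3$, and put $\delta=(u-\rho)\eps\tau/12$. Obtain $\zeta_0$ from $\xi_0$ by filling each empty site of $[-\eps T/3,0)$ independently with probability $(u-\rho)/(1-\rho)$. We call the discrepancies of $(\zeta_t,\xi_t)$ the packet. W.o.p.\ the packet has at least $2\delta L$ particles. By Lemmas \ref{packet} and \ref{speed}, w.o.p.\ it lies in $((c(\rho)-\eps)T,MT]$ at time $T$.

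Assume these events, and suppose that both alternatives of the proposition fail. Consider the pair $(\eta,\zeta)$. At time $0$ its negative discrepancies lie in $(-\infty,0)$ and its positive ones in $[0,\infty)$. At time $T$ its negative discrepancies are the sites of the packet that are empty in $\eta_T$, and there are at least $\delta L$ of them. There is also a site $x\le(c(\rho)-\eps)T$ with $\eta_T(x)>\xi_T(x)=\zeta_T(x)$. This positive discrepancy is to the left of all the negative ones, so its tag has made at least $\delta L$ crossings. By Lemma \ref{speed}, w.o.p.\ any such tag started in $[0,2MT]$. Lemma \ref{cross} and a union bound finish the proof. $\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Proposition \ref{prop2}}\label{sec:p2}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Here $\LL$ is the truncated generator. We have $\LL\eta(x)=J_{x-1}-J_x$, where
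$$
J_x(\eta)=\sum_{y\le x<z}\big\{q(z-y)\eta(y)(1-\eta(z))-q(y-z)\eta(z)(1-\eta(y))\big\}
$$
is bounded by $\sum_z|z|p(z)$. A bar with index $i$ denotes the average over the block $[i,i+K)$. Put $e_i(\eta)=|\bar J_i-F(\bar\eta_i)|$. We need the following form of the one-block estimate.

\begin{lemma}\label{oneblock}
For every $\eps>0$ and any initial law, w.o.p.
$$
\int_0^{L/\tau}\sum_{|i|\le R}e_i(\eta_t)\,dt\le\eps L^2 .
$$
\end{lemma}

\no\textbf{Proof:} Let $Y_z=K^{-1}\sum_y\eta(y)(1-\eta(y+z))$, where the sum is over the $y$ such that $y$ and $y+z$ lie in $[i,i+K)$. Counting the pairs that overlap the ends of the block shows that
$$
\Big|\bar J_i-\sum_zzq(z)Y_z\Big|\le\frac2K\sum_zz^2p(z).
$$
Suppose that the law of $\eta$ is invariant under permutations of the block. Given $\bar\eta_i$, the variable $Y_z$ has mean $\bar\eta_i(1-\bar\eta_i)+O(|z|/K)$. Its variance is $O(1/K)$, because disjoint pairs have covariance $O(1/K)$. So $\EE e_i\le CK^{-1/2}$ for such a law.

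Now fix an initial configuration, and let $\mu_0$ be the average of its point mass and $\nu_{1/2}$. Apply Lemma \ref{entropy} with $\rho=1/2$ and $\Lambda=[-2R,2R]$. The initial entropy is at most $CL$, and the sum of the boundary terms is bounded above by a constant. With $t_0=L^{3/4}$ we get $\int_0^{t_0}D_\Lambda\,dt\le CL$.

Let $\Delta_i$ now be the Hellinger distance on $\Lambda$ between $\mu_t$ and its symmetrization over $[i,i+K)$. Then $\EE e_i\le CK^{-1/2}+C\Delta_i$, and $\sum_{|i|\le R}\Delta_i^2\le CK^5D_\Lambda$ by Lemma \ref{perm}. The Cauchy--Schwarz inequality gives
$$
\frac1{t_0L}\,\EE\int_0^{t_0}\sum_{|i|\le R}e_i(\eta_t)\,dt\le CK^{-1/2}+C(K^5/t_0)^{1/2}\le CL^{-1/16}.
$$
Since $e_i\ge0$, twice this bound holds when we start from the fixed configuration.

Cover $[0,L/\tau]$ by $O(L^{1/4})$ consecutive intervals of length $t_0$. The corresponding integrals, divided by $t_0L$, are bounded, and by the Markov property their conditional means are at most $CL^{-1/16}$. By Azuma's inequality their sum is at most $\eps L^{1/4}$ w.o.p. $\square$

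\bigskip

\no\textbf{Proof of Proposition \ref{prop2}:} Put $\alpha=\eta-\zeta$ and $\beta=\zeta'-\eta$. Their currents are $J^\alpha=J(\eta)-J(\zeta)$ and $J^\beta=J(\zeta')-J(\eta)$. Let
$$
\omega(n)=K^{-2}(K-|n|)^+,\qquad\psi(n)=\sum_{j<n}\omega(j),\qquad I=\sum_{x,y}\psi(y-x)\alpha(x)\beta(y).
$$
The function $\psi$ increases from $0$ to $1$, vanishes for $n\le-K+1$, and is at least $1/2$ for $n\ge1$. So $I_0\le K^2$, and the number of pairs in the statement is at most $2I_T$.

Stop the process when a particle of $\alpha$ first lies to the left of $-R/2$, or a particle of $\beta$ to the right of $R/2$. By Lemma \ref{speed}, w.o.p.\ this does not happen by time $T$. Note that $K^2\omega(y-x)$ is the number of blocks containing both $x$ and $y$. Summation by parts therefore gives
\begin{eqnarray}\label{LI}
\LL I&=&\sum_i\big(\bar\alpha_i\bar J^\beta_i-\bar\beta_{i+1}\bar J_i^\alpha\big)\\
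&&+\sum_{x,y}q(y-x)\alpha(x)\beta(y)\big[\psi(y-x)+\psi(x-y)-2\psi(0)\big].\nonumber
\end{eqnarray}
The second sum comes from the marks that exchange a particle of $\alpha$ with a particle of $\beta$. These are the only marks that change both.

Before the stopping time only $|i|\le R$ and $|x|\le R$ contribute, since $K+\ell<R/2$. The bracket is at most $2|y-x|/K$, so the second sum is at most $CL/K$. Replacing $\bar\beta_{i+1}$ by $\bar\beta_i$ also costs at most $CL/K$. If we further replace each averaged current by $F$ of the averaged density, the $i$th term becomes
$$
\bar\alpha_i\big(F(\bar\zeta'_i)-F(\bar\eta_i)\big)-\bar\beta_i\big(F(\bar\eta_i)-F(\bar\zeta_i)\big)=-m\,\bar\alpha_i\bar\beta_i(\bar\alpha_i+\bar\beta_i)\le0 .
$$
Hence
$$
\LL I\le\frac{CL}K+C\sum_{|i|\le R}\big(e_i(\zeta)+e_i(\eta)+e_i(\zeta')\big),
$$
and by Lemma \ref{oneblock} the time integral of $\LL I$ is at most $\eps L^2/8$ w.o.p.

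It remains to bound the stopped martingale $\mathcal M_t=I_t-I_0-\int_0^t\LL I\,ds$. A mark of length $n$ changes $I$ by at most $2n\le L$, and only if it has an endpoint in $[-R,R]$. By the second moment assumption, $\langle\mathcal M\rangle_T\le CL^2$. Since the jumps of $\mathcal M/L$ are bounded by $1$, the process $\exp(\mathcal M_t/L-\langle\mathcal M\rangle_t/L^2)$ is a supermartingale. So $\PP(\mathcal M_T\ge\eps L^2/8)\le Ce^{-\eps L/8}$, and $2I_T\le\eps L^2$ w.o.p. $\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm1}}\label{sec:t1}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We shall restart the process many times, so we need more general initial data. Consider a random triple $\eta_0^\rho\le\eta_0\le\eta_0^\lambda$. Let $B$ be its set of second class particles in $(-\infty,0]$, and $B'$ its set of third class particles in $(0,\infty)$. We call the triple \emph{balanced} if $\eta^\rho_0$ has law $\nu_\rho$, $\eta_0^\lambda$ has law $\nu_\lambda$, and $|B|=|B'|<\infty$ almost surely. The joint law is otherwise arbitrary. The quantities $l_t,r_t,G_t,X_t,N_t$ are defined as before, and $G_0(0)=0$.

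\begin{lemma}\label{location}
Let $\eps>0$ and $t\le L/\tau$. For a balanced triple under the truncated dynamics, $|X_t-vt|\le\eps L$ w.o.p.
\end{lemma}

\no\textbf{Proof:} Let $u\in\{\rho,\lambda\}$ and let $\eps'>0$ be small. The net flux of $\eta^u$ from $(-\infty,x]$ to $(x,\infty)$ differs from $Q^u_t$ by at most $|x|$. It differs from $\int_0^tJ_x(\eta^u_s)\,ds$ by a martingale with unit jumps at a bounded rate. So w.o.p.\ $Q_t^u$ is within $3\eps'L$ of the average of $\int_0^t\bar J_i\,ds$ over $0\le i<\eps'L$.

By Lemma \ref{oneblock}, w.o.p.\ we can replace $\bar J_i$ by $F(\bar\eta^u_i)$ at a cost $\eps'L$. At each time $\PP(|\bar\eta_i^u-u|>\eps')\le2\exp(-2\eps'^2K)$. By Markov's inequality, w.o.p.\ we can then replace $F(\bar\eta_i^u)$ by $F(u)$ at a cost $C\eps'L$.

Now $F(\lambda)-F(\rho)=v(\lambda-\rho)$. By (\ref{G}) and Hoeffding's inequality, w.o.p.
$$
|G_t(x)-(\lambda-\rho)(x-vt)|\le C\eps'L\qquad\textrm{for }|x-vt|\le2\eps L,
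$$
with $C$ independent of $\eps'$. Since $G_t$ is nondecreasing, it suffices to take $\eps'$ small. $\square$

\medskip

We now fix the constants. Let
$$
g=m(\lambda-\rho)=c(\rho)-v=v-c(\lambda),\qquad A=4/g,
$$
and choose an integer $j\ge32MA$. Take $\tau\in(0,1)$ with $\tau\le A/j$ and $4A\le1/\tau$. Let $\delta$ be given by Proposition \ref{prop1} with $\eps=g/2$, small enough to work for both densities $\rho$ and $1-\lambda$. Put $\delta_0=\delta/2$. We say that the time $t$ is \emph{$L$-good} if
$$
N_t\le\delta_0L,\qquad l_t\ge X_t-L,\qquad r_t\le X_t+L .
$$
Recall $b(L)$ from Lemma \ref{trunc}.

\begin{lemma}\label{step}
Let $AL\le T\le2AL$. Consider a balanced triple such that $|B|\le\delta_0L$ and $B\cup B'\subset[-L,L]$ almost surely. Under the original dynamics, the probability that $T$ is not $L/2$-good is at most $Cb(L)$ plus a negligible term.
\end{lemma}

\no\textbf{Proof:} We first use the truncated dynamics, and all assertions about it hold w.o.p. Put $s=T/j$, so that $|v|s\le Ms\le L/16$. By Lemma \ref{location},
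\begin{equation}\label{Xi}
|X_{is}-vis|\le L/16,\qquad1\le i\le j .
\end{equation}

\no\emph{The number of misplaced particles.} Let $\zeta_0=\eta^\rho_0+\mathbf 1_B$ and $\zeta_0'=\eta_0^\lambda-\mathbf 1_{B'}$. Let $B_t$ and $B'_t$ be the supports of $\zeta_t-\eta^\rho_t$ and $\eta_t^\lambda-\zeta'_t$. The second class particles are those of $B_t$ and those of $\alpha_t=\eta_t-\zeta_t$. The third class particles are those of $B'_t$ and those of $\beta_t=\zeta'_t-\eta_t$.

Proposition \ref{prop2} applies to $\zeta\le\eta\le\zeta'$, and we use it with $\eps=\delta_0^2/4$. At each time $t=is$, either $\alpha_t$ has at most $\delta_0L/2$ particles in $(-\infty,X_t]$, or $\beta_t$ has at most $\delta_0L/2$ particles in $(X_t,\infty)$. Therefore
\begin{equation}\label{Nt}
N_t\le\frac{\delta_0L}2+\max\big\{|B_t\cap(-\infty,X_t]|,\,|B'_t\cap(X_t,\infty)|\big\}\le\delta L .
\end{equation}

Next apply Proposition \ref{prop1} to $\eta^\rho\le\zeta$, with the origin moved to $-L$. The second alternative is impossible, since $|B_T|\le\delta_0L$. So $B_T$ lies to the right of $-L+(v+g/2)T\ge vT+L$. By symmetry $B'_T$ lies to the left of $vT-L$. By (\ref{Xi}) the maximum in (\ref{Nt}) vanishes at $t=T$, and $N_T\le\delta_0L/2$.

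\medskip

\no\emph{The ends of the interface.} Put $a_i=\max\{L-igs/2,\,L/4\}$. We show by induction that
\begin{equation}\label{li}
l_{is}\ge vis-a_i,\qquad0\le i\le j .
\end{equation}
This holds for $i=0$. Let $x_i=\lceil vis-a_i\rceil$. Apply Proposition \ref{prop1} on $[is,(i+1)s]$, with the origin at $x_i$, to $\eta^\rho_{is}$ and to the configuration obtained from $\eta_{is}$ by deleting the second class particles to the left of $x_i$. When (\ref{li}) holds, nothing is deleted. By (\ref{Xi}),
$$
x_i+Ms\le v(i+1)s-L/8+1<X_{(i+1)s},
$$
so (\ref{Nt}) excludes the second alternative. Hence
$$
l_{(i+1)s}>x_i+(v+g/2)s\ge v(i+1)s-a_{i+1},
$$
which proves (\ref{li}). As $a_j=L/4$, we get $l_T\ge X_T-L/2$. By symmetry $r_T\le X_T+L/2$. Thus $T$ is $L/2$-good for the truncated dynamics.

\medskip

\no\emph{Removing the truncation.} For the truncated triple, $X_T$ and all the misplaced particles lie in $(-R,R)$. Apply Lemma \ref{trunc} and its symmetric version. Outside an event of the stated probability, the original and the truncated triples agree on $[-R,R]$ at time $T$. Moreover neither has a second class particle to the left of $-R$ or a third class particle to the right of $R$. The two triples then have the same centre and the same misplaced particles. $\square$

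\bigskip

\no\textbf{Proof of Theorem \ref{thm1}:} We return to the initial law of the introduction. Given $\gamma$, fix $k$ so large that the negligible terms in Lemmas \ref{step} and \ref{trunc} are $O(L^{-\gamma})$. We claim that for all $s\ge0$ and $AL\le T\le2AL$,
\begin{equation}\label{onestep}
\PP\big(s\textrm{ is }L\textrm{-good, }s+T\textrm{ is not }L/2\textrm{-good}\big)\le C\big(b(L)+L^{-\gamma}\big).
\end{equation}

To see this we build a balanced triple as a mixture. With probability $\lambda-\rho$, take the triple at time $s$ seen from $X_s$. If $s$ is not $L$-good, replace its middle configuration by the sharp one, which equals the lower configuration on $(-\infty,0]$ and the upper one on $(0,\infty)$. With the remaining probability, take the translation invariant pair of Lemma \ref{palm} at time $s$, conditioned to agree at the origin, and use the sharp middle configuration. By Lemma \ref{palm} the outer configurations of the mixture have laws $\nu_\rho$ and $\nu_\lambda$. So Lemma \ref{step} applies to it, and (\ref{onestep}) follows from the Markov property on dividing by $\lambda-\rho$.

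Fix a large $n_0$, and put $L_0=2^{n_0}$. Suppose first that $t\ge4AL_0$. Write $t=A'2^{n_1+1}$ with $A\le A'<2A$ and $n_1>n_0$, and let $t_n=t-A'2^{n+1}$. Then $t_{n-1}-t_n=A'2^n$, and $t_{n_1}=0$ is $2^{n_1}$-good. Also
$$
\sum_{n\ge n_0}b(2^n)\le(k+1)\sum_{|z|>L_0/k}|z|p(z)\sum_{n:\,2^n<k|z|}2^n\le4k^2\,V(L_0/k).
$$
By (\ref{onestep}), the time $t_{n_0}$ is $L_0$-good except with probability $C(V(L_0/k)+L_0^{-\gamma})$. Note that $t-t_{n_0}\le4AL_0$. If $t<4AL_0$, the same is true with $t_{n_0}=0$.

Finally apply Lemma \ref{trunc}(ii) and its symmetric version on $[t_{n_0},t]$, with $L=L_0$ and the origin at $X_{t_{n_0}}$. We obtain, for all $t$,
$$
\PP(r_t-l_t>4ML_0/\tau)\le C\big(V(L_0/k)+L_0^{-\gamma}\big).
$$
For large $w$, take the largest $n_0$ with $4ML_0/\tau<w$. Small values of $w$ are covered by enlarging $C$. $\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
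\section{Proof of Theorem \ref{thm2}}\label{sec:t2}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

From now on the dynamics is the original one. If the interface is not tight, the supremum in the theorem is bounded away from zero and there is nothing to prove. So we assume tightness. The idea is that one long jump over the interface can put a second class particle so far to the left that it has no time to return.

We treat two cases together.
\begin{enumerate}
\item[(i)] The densities are arbitrary, $\bar p(n)=p(-n)$ and $i=0$. A \emph{link} between $y<z$ is a mark $(z,y)$.
\item[(ii)] We have $\rho>0$, $\bar p(n)=p(n)$ and $i=1$. A link between $y<z$ is a mark $(y,z)$.
\end{enumerate}
In both cases, if $z$ carries a second class particle and $\eta^\rho(y)=i$, then just after a link there is a second class particle at $y$. We prove the lower bound with $\sum_{n\ge4w}n^2\bar p(n)$ in place of $V(4w)$. This is enough, because the symmetry turns the case $\lambda<1$ into the case $\rho>0$. Indeed it maps our initial law to the one for the densities $(1-\lambda,1-\rho)$, up to recentring at the neighbouring discrepancy.

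Fix $a>0$ with $p(a)>0$, and an integer $J$. Let $Y(y)=\{y,y+a,\dots,y+Ja\}$ in case (i), and $Y(y)=\{y,y-a,\dots,y-Ja\}$ in case (ii). If $\eta^\rho$ takes the value $i$ somewhere in $Y(y)$, then at most $J$ marks inside $Y(y)$ bring this value to $y$.

Fix an integer $t$. A \emph{candidate} is a triple of integers $(s,n,j)$ with
$$
0\le s<t,\qquad n\ge\max\Big\{4w,\ 64(t-s)\sum_x|x|p(x)\Big\},\qquad n/4<j\le n/2 .
$$
Its sites are $z=X_s+j$ and $y=z-n$. Let $Z$ be the number of links between $y$ and $z$ during $(s+1/2,s+1]$, summed over all candidates. Since $X_s$ is known at time $s$, the variable $Z$ is Poisson. Its mean is $\Theta_t=\frac12\sum_{(s,n,j)}\bar p(n)$, which is finite by the first moment assumption. For large $w$, counting the candidates gives
\begin{equation}\label{Theta}
\lim_{t\to\infty}\Theta_t\ge c_4\sum_{n\ge4w}n^2\bar p(n).
\end{equation}
Here and below the positive constants $c_4,\dots,c_7$ do not depend on $w$ or $t$.

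Call a candidate \emph{admissible} if $r_s\le X_s+n/4$, the site $z$ carries a second class particle at time $s$, and $\eta_s^\rho$ takes the value $i$ in $Y(y)$. Let $w$ be large, and fix $s$ and $n$. With probability at least $1/2$ we have $r_s\le X_s+n/4$, and $\eta_s^\lambda(z)>\eta_s^\rho(z)$ for a fraction at least $(\lambda-\rho)/2$ of the values of $j$. This follows from tightness, (\ref{centre}), Lemma \ref{palm} and the law of large numbers. All these sites $z$ are to the right of $r_s$, so they carry second class particles. By Lemma \ref{palm} again, we can fix $J$ so that $Y(y)$ misses the value $i$ with probability at most $(\lambda-\rho)/8$. So the expected fraction of admissible values of $j$ is at least $(\lambda-\rho)/8$.

For an admissible candidate, let $E$ be the event that the marks touching $Y(y)\cup\{z\}$ during $(s,s+1]$ are exactly the following: first those that bring the value $i$ to $y$, before time $s+1/2$, and then one link between $y$ and $z$, after time $s+1/2$. Given the past at time $s$, this event has probability at least $c_5\bar p(n)$.

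On $E$ there is a second class particle at $y\le X_s-n/2$ at time $s+1$. Follow its tag up to time $t$. Follow also the tag of the third class particle that is at $r_s\ge X_s$ at time $s$. On $E$ this second tag stays outside $Y(y)\cup\{z\}$ until time $s+1$, so Lemma \ref{speed} applies to both tags conditionally on $E$. By Markov's inequality and the choice of $n$, with conditional probability at least $1/2$ neither tag moves by more than $n/8$. In that case we call the candidate \emph{successful}, and we have $r_t-l_t\ge n/4\ge w$.

The number $Z'$ of successful candidates satisfies $Z'\le Z$ and $\EE Z'\ge c_6\Theta_t$. If $\Theta_t>0$, the Cauchy--Schwarz inequality gives
$$
\PP(r_t-l_t\ge w)\ge\PP(Z'>0)\ge\frac{(c_6\Theta_t)^2}{\Theta_t+\Theta_t^2}\ge c_7\min\{1,\Theta_t\}.
$$
Letting $t\to\infty$ and using (\ref{Theta}) completes the proof. $\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
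\section{Proof of Theorem \ref{thm3}}\label{sec:t3}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Started from the Heaviside configuration $\eta_0$, the process is a Markov chain on the countable set
$$
\BB=\Big\{\eta:\sum_{x\le0}\eta(x)=\sum_{x>0}(1-\eta(x))<\infty\Big\}.
$$
Every configuration that is empty far to the left and full far to the right has exactly one translate in $\BB$. As in \cite{SS}, we apply the generator to the number of inversions
$$
f(\eta)=\#\{x<y:\eta(x)=1,\ \eta(y)=0\}.
$$
Its drift has no definite sign when $p(-n)>p(n)$ for some $n>0$. We compensate for this by adding the logarithm of the law of the process to $f$.

For $n\ge1$ let $A_n$ be the number of sites $x$ with $\eta(x)=1$ and $\eta(x+n)=0$. The number of sites with $\eta(x)=0$ and $\eta(x+n)=1$ is then $A_n+n$. We have $A_n\le nA_1$ and $A_1^2\le2f$. A jump of displacement $z$ changes $f$ by $-z$. The configurations of $\BB$ with $f=n$ correspond to the partitions of $n$, so $\sum_{\eta\in\BB}e^{-\chi f(\eta)}<\infty$ for every $\chi>0$.

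The total jump rate is at most $C(A_1+1)$, and the upward part of the drift of $f$ is
$$
\sum_{n\ge1}np(-n)(A_n+n)\le C(\sqrt f+1).
$$
By stopping and Jensen's inequality, the expected sum of the upward jumps of $f$ up to time $t$ is at most $C(1+t)^2$. Since $f(\eta_0)=0$ and $f\ge0$, the same bound holds for the downward jumps and for $\EE f(\eta_t)$. For $0<\eps\le1$, let $\pi=\pi_\eps$ be the law of the chain at an independent exponential time of rate $\eps$, and put $a_n=\pi(A_n)<\infty$.

\begin{lemma}\label{boundaries}
The number $a_1$ is bounded uniformly in $\eps$.
\end{lemma}

\no\textbf{Proof:} For $\chi,\delta\in(0,1)$ let $\phi=\frac12\log(\pi+\delta)+\chi f$. The bounds above justify Dynkin's formula $\pi(\LL\phi)=\eps(\pi(\phi)-\phi(\eta_0))$. By Jensen's inequality $\pi(\phi)\ge-\frac12\log\sum_\eta e^{-2\chi f(\eta)}$. So $\pi(\LL\phi)\ge-C_\chi$, where $C_\chi$ depends on neither $\eps$ nor $\delta$. For a transition $\eta\to\eta'$,
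$$
\frac{\pi(\eta)}2\log\frac{\pi(\eta')+\delta}{\pi(\eta)+\delta}\le\sqrt{\pi(\eta)\pi(\eta')}-\pi(\eta)+\pi(\eta)\sqrt{\frac\delta{\pi(\eta)+\delta}}.
$$
By dominated convergence, the contribution of the last term vanishes as $\delta\to0$.

Let $\sum^{(n)}$ denote the sum over the pairs $(x,\eta)$ with $\eta(x)=1$ and $\eta(x+n)=0$, and put
$$
s_n=\sum\nolimits^{(n)}\sqrt{\pi(\eta)\pi(\eta^{x,x+n})},\qquad
D_n=\sum\nolimits^{(n)}\Big(\sqrt{\pi(\eta)}-\sqrt{\pi(\eta^{x,x+n})}\Big)^2 .
$$
Then $D_n=2a_n+n-2s_n$, and we have shown that
$$
\sum_{n\ge1}\Big\{p(n)\big(s_n-a_n-\chi na_n\big)+p(-n)\big(s_n-a_n-n+\chi n(a_n+n)\big)\Big\}\ge-C_\chi .
$$
Eliminating $s_n$ and enlarging $C_\chi$, we get
\begin{equation}\label{balance}
\frac12\sum_{n\ge1}(p(n)+p(-n))D_n+\chi\sum_{n\ge1}n\,(p(n)-p(-n))\,a_n\le C_\chi .
\end{equation}

Choose $n_0$ larger than the steps of some path from $0$ to $1$, and such that
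$$
\sum_{|z|\le n_0}zp(z)-\sum_{n>n_0}n^2p(-n)\ge\frac m2 .
$$
Let $D=\sum_{n\le n_0}(p(n)+p(-n))D_n$. For $n\le n_0$, the transposition of $x$ and $x+n$ is a product of a bounded number of transpositions along the steps of translates of that path. The triangle inequality in $\ell^2(\BB)$, followed by summation over $x$, gives $D_n\le CD$. Next, for $2\le n\le n_0$,
\begin{eqnarray*}
a_n-a_1&=&\sum_x\pi\big[\eta(x-1)\big(\eta(x)-\eta(x+n-1)\big)\big]\\
&=&\sum\nolimits^{(n-1)}\eta(x-1)\big(\pi(\eta)-\pi(\eta^{x,x+n-1})\big).
\end{eqnarray*}
By the Cauchy--Schwarz inequality,
$$
|a_n-a_1|\le\sqrt{2D_{n-1}(2a_{n-1}+n)}\le C\sqrt{D(a_1+1)} .
$$
We use this in (\ref{balance}) for $n\le n_0$, and $0\le a_n\le na_1$ for $n>n_0$. With $C$ independent of $\chi$, we obtain
$$
\frac D2+\frac{\chi m}2a_1\le C_\chi+\chi C\sqrt{D(a_1+1)}\le C_\chi+\frac D2+\frac{\chi^2C^2}2(a_1+1).
$$
It remains to fix $\chi\le m/(2C^2)$. $\square$

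\bigskip

Few boundaries do not by themselves imply a short interface, since the boundaries may be far apart. We show that in any case some isolated group of them is in equilibrium.

\medskip

\no\textbf{Proof of Theorem \ref{thm3}:} For $\xi\in\BB$ and $j\ge1$ let
$$
\mu_\eps(\xi,j)=\sum_x\pi_\eps\{\eta:\eta(x+\cdot)=\xi\textrm{ on }[-j,j]\},
$$
which is nonincreasing in $j$. Choose a sequence $\eps\to0$ along which all these numbers converge in $[0,\infty]$, and put $\mu(\xi)=\lim_j\lim_\eps\mu_\eps(\xi,j)$. We show that $\mu$ is a finite, nonzero and stationary measure on $\BB$.

\emph{The measure is finite.} Let $E\subset\BB$ be finite and $j$ large. Each occurrence in $\eta$ of some $\xi\in E$ determines a hole of $\eta$ followed by a particle, namely the leftmost particle of the copy of $\xi$. Different occurrences determine different particles, since no two elements of $\BB$ are translates of each other. So $\sum_{\xi\in E}\mu_\eps(\xi,j)\le a_1+1$, and $\mu(\BB)<\infty$ by Lemma \ref{boundaries}.

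\emph{The measure is not zero.} A configuration in $\BB$ is described by the lengths of its $2A_1$ finite runs of equal values. Regard this vector as a point of the disjoint union of the compact spaces $\{1,2,\dots,\infty\}^{2a}$, $a\ge0$. By Lemma \ref{boundaries} its laws are tight, so they converge along a further subsequence. Add to a limit point the initial infinite run of zeros and the final infinite run of ones. Somewhere in it, an infinite run of zeros is followed by a finite word and then by an infinite run of ones. This piece is a translate of an element of $\BB$. As $\BB$ is countable, some $\xi$ arises in this way with positive probability. For each $j$, containing a copy of the restriction of $\xi$ to $[-j,j]$ is an open condition. Hence $\mu(\xi)$ is at least that probability.

\emph{The measure is stationary.} Let $P_t$ be the transition function of the chain. We have $\pi_\eps\ge e^{-\eps t}\pi_\eps P_t$. Fix $\xi'$, $j'$ and a finite set $E\subset\BB$, and start the process from any configuration equal to some $\xi\in E$ on $[-j,j]$. By the Feller property, it equals $\xi'$ on $[-j',j']$ at time $t$ with probability at least $P_t(\xi,\xi')-o(1)$, where $o(1)$ tends to zero as $j\to\infty$. So for large $j$
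$$
\mu_\eps(\xi',j')\ge e^{-\eps t}\sum_{\xi\in E}\mu_\eps(\xi,j)\big(P_t(\xi,\xi')-o(1)\big).
$$
Letting successively $\eps\to0$, $j\to\infty$, $j'\to\infty$ and $E\uparrow\BB$ gives $\mu\ge\mu P_t$. Both sides have the same finite mass, so they are equal.

Thus $\mu/\mu(\BB)$ is a stationary blocking measure. If $\mu(\xi)>0$, then $P_t(\xi,\cdot)\le\mu/\mu(\xi)$ for all $t$, so the chain started from $\xi$ is tight in $\BB$. The Heaviside configuration lies between two translates of $\xi$, and the coupling preserves order. Hence $l_t$ and $r_t$ are tight. $\square$

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic Results on the Exclusion Process}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The statements about the truncated dynamics assume that $p(\cdot)$ has finite second moment and that $L$ is large. We have $e^{2\theta\ell}=\sqrt L$, and $|z|\le\theta z^2$ when $|z|>1/\theta$. So for every fixed $K_0\ge0$,
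\begin{equation}\label{expmom}
\sum_{|z|>K_0}|z|q(z)e^{2\theta|z|}\le e^2\sum_{|z|>K_0}|z|p(z)+\theta\sqrt L\sum_zz^2p(z),
\end{equation}
and the last term tends to zero as $L\to\infty$.

\begin{lemma}\label{speed}
Condition on the past up to a stopping time, and let $W_t$ be the total length of the jumps made by a given tag in the next $t$ units of time. Then $\EE W_t\le2t\sum_z|z|p(z)$. If only jumps of length at most $\ell$ are counted, then $\PP(W_t\ge y)\le e^{\theta(Mt/2-y)}$. The sum of this bound over the integers $y\ge Mt$ is negligible for $t\ge\tau L$.
\end{lemma}

\no\textbf{Proof:} Marks of displacement $z$ touch the tag at rate $2p(z)$. So $W_t$ is stochastically smaller than a compound Poisson variable with jumps $|z|$ at rate $2p(z)$. In the truncated case (\ref{expmom}) gives $\EE e^{\theta W_t}\le e^{\theta Mt/2}$. $\square$

\medskip

The compound Poisson variable has finite mean and is the same for all tags. So only finitely many tags pass a given point in a bounded time, and $l_t$, $r_t$ and $G_t$ are finite.

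\begin{lemma}\label{trunc}
Let $T\le L/\tau$, let $\xi_0\le\eta_0$ agree on $(-\infty,-L)$, and put
$$
b(L)=L\sum_{|z|>\ell}(L+|z|)p(z).
$$
The following hold outside an event whose probability is at most $Cb(L)$ plus a negligible term.
\begin{enumerate}
\item[(i)] The restrictions of $\xi_T$ and $\eta_T$ to $[-R,R]$ are the same for the original and the truncated dynamics.
\item[(ii)] For the original dynamics, $\xi_T=\eta_T$ on $(-\infty,-R)$.
\end{enumerate}
\end{lemma}

\no\textbf{Proof:} Call a mark long if its length exceeds $\ell$. Except with probability $Cb(L)$, every long mark up to time $T$ lies entirely to the left of $-2R$ or entirely to the right of $2R$. We work on this event.

(i) Consider the discrepancies between the original and the truncated evolution of one configuration. At each long mark, erase the tags at its endpoints and give new tags to the discrepancies found there. A discrepancy in $[-R,R]$ at time $T$ then has a tag that was born at an endpoint $x$ of a long mark, with $|x|>2R$, and that has travelled at least $|x|-R$ along short marks. Long marks touch each site at rate at most $2$. By Lemma \ref{speed} with $t=L/\tau$, the expected number of such tags is negligible.

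(ii) Follow a tag of the pair $(\eta,\xi)$ until it first enters $(-\infty,-R)$. All the long marks it has used by then lie to the right of $2R$. So it has travelled at least $x+R$ along short marks, either from its initial position $x\ge-L$ or from an endpoint $x>2R$ of a long mark. We conclude as in (i). $\square$

\medskip

Without the conditioning on $U_0$, the pair $(\eta^\rho_t,\eta^\lambda_t)$ is translation invariant and has marginals $\nu_\rho$ and $\nu_\lambda$.

\begin{lemma}\label{palm}
For the initial law of the introduction, the law of $(\eta^\rho_t,\eta^\lambda_t)$ seen from $X_t$ is that of the translation invariant pair at time $t$, conditioned to have a discrepancy at the origin. In particular its marginals are at most $\nu_\rho/(\lambda-\rho)$ and $\nu_\lambda/(\lambda-\rho)$.
\end{lemma}

\no\textbf{Proof:} Consider the translation invariant pair. For each discrepancy $x$ at time $0$, define $X^x_t$ like $X_t$, with $x$ in the role of the origin. By (\ref{G}), passing from one initial discrepancy to the next lowers $G_t$ by $1$. So $x\mapsto X_t^x$ is a bijection from the discrepancies at time $0$ onto those at time $t$, and it commutes with translations. For a set $E$ of pairs, let $E_y$ be the event that the pair at time $t$ seen from $y$ belongs to $E$. Then
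$$
\sum_y\PP(X^0_t=y,\,E_y)=\sum_y\PP(X_t^{-y}=0,\,E_0)=\PP(\eta_t^\rho(0)\ne\eta_t^\lambda(0),\,E_0).
$$
Dividing by $\lambda-\rho$ gives the result. $\square$

\medskip

We end with two facts about entropy. The Hellinger distance between two laws is the $L^2$ distance between the square roots of their densities. It decreases when marginals are taken, its square is convex, and it bounds the total variation distance. For a law $\mu$, an interval $\Lambda$ and a permutation $\sigma$ of finitely many sites of $\Lambda$, let $d_\Lambda(\sigma)$ be the distance between the marginal of $\mu$ on $\Lambda$ and its image under $\sigma$. For a transposition we write $d_\Lambda(y,z)$, and we put
$$
D_\Lambda=\frac12\sum_{y,z\in\Lambda}q(z-y)\,d_\Lambda(y,z)^2 .
$$

Fix $0<\rho<1$, and let $H_\Lambda$ be the entropy of the marginal of $\mu$ on $\Lambda$ relative to $\nu_\rho$. Define
$$
\kappa(a,b)=a\log\frac ab-a+b\ge0,\qquad s(b)=\kappa(b,\rho)+\kappa(1-b,1-\rho).
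$$
For $y\in\Lambda$ and $z\notin\Lambda$, let $b$ be the conditional mean of $\eta(z)$ given the configuration on $\Lambda$, and put
$$
S_1=\EE[\eta(y)\kappa(1-b,1-\rho)],\qquad S_0=\EE[(1-\eta(y))\kappa(b,\rho)],\qquad S=\EE s(b).
$$
Thus $S_0,S_1\le S$. Given the configuration on $\Lambda\setminus\{y\}$, let $\pi_{ij}$ be the conditional probability that $(\eta(y),\eta(z))=(i,j)$, and let $a$ be the conditional mean of $\eta(y)$. Put $\hat\pi_{10}=a(1-\rho)$ and $\hat\pi_{01}=(1-a)\rho$. By the homogeneity of $\kappa$,
$$
S_1=\EE\kappa(\pi_{10},\hat\pi_{10}),\qquad S_0=\EE\kappa(\pi_{01},\hat\pi_{01}).
$$
Finally let
$$
\Phi_\Lambda(y,z)=q(z-y)\big\{S_1-\EE\kappa(\pi_{10},\hat\pi_{01})\big\}+q(y-z)\big\{S_0-\EE\kappa(\pi_{01},\hat\pi_{10})\big\}.
$$

\begin{lemma}\label{entropy}
Let $\mu_t$ be the law of the truncated process. Suppose either that $\Lambda$ is finite and $\mu_0\ge\nu_\rho/2$ as measures, or that $\Lambda=(-\infty,x]$ and $d\mu_0/d\nu_\rho$ is a positive function of finitely many coordinates. Then
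$$
\frac d{dt}H_\Lambda\le-D_\Lambda+\sum_{y\in\Lambda,\,z\notin\Lambda}\Phi_\Lambda(y,z).
$$
In the second case $H_\Lambda$, its time derivative and $D_\Lambda$ are bounded in $x$, and they decay faster than exponentially as $x\to-\infty$, locally uniformly in $t$.
\end{lemma}

\no\textbf{Proof:} In the second case, $d\mu_t/d\nu_\rho$ is obtained from $d\mu_0/d\nu_\rho$ by applying the exclusion semigroup of the finite range kernel $q(-\cdot)$. So it is bounded above and away from zero, and its oscillation in the coordinate $y$ decays faster than exponentially in $|y|$, see \cite[Theorem I.3.9]{L}. This gives the last assertion and justifies the computation below.

Let $g$ be the density of the marginal on $\Lambda$. Then
$$
\frac d{dt}H_\Lambda=\sum_{y,z}q(z-y)\,\EE\Big[\eta(y)(1-\eta(z))\log\frac{g(\eta^{y,z})}{g(\eta)}\Big].
$$
For $y,z\in\Lambda$ we use the inequality $g\log(g'/g)\le g'-g-(\sqrt{g'}-\sqrt g)^2$. It shows that these terms add up to at most
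\begin{eqnarray*}
\lefteqn{-D_\Lambda+\sum_{y,z\in\Lambda}q(z-y)\,\EE[\eta(z)-\eta(y)]}\\
&&=-D_\Lambda+\sum_{y\in\Lambda,\,z\notin\Lambda}\big(q(z-y)-q(y-z)\big)\,\EE[\eta(y)-\rho].
\end{eqnarray*}
Now let $y\in\Lambda$ and $z\notin\Lambda$. Emptying the site $y$ multiplies $g$ by $\hat\pi_{01}/\hat\pi_{10}$, and $a-\rho=\hat\pi_{10}-\hat\pi_{01}$. So the total coefficient of $q(z-y)$ is
$$
\EE\Big[\pi_{10}\log\frac{\hat\pi_{01}}{\hat\pi_{10}}+\hat\pi_{10}-\hat\pi_{01}\Big]=S_1-\EE\kappa(\pi_{10},\hat\pi_{01}).
$$
The coefficient of $q(y-z)$ is the same with the indices $0$ and $1$ exchanged. $\square$

\begin{lemma}\label{perm}
Let $B$ be an interval of at most $2K$ sites, let $B^+$ be the set of sites within distance $K$ of $B$, and let $\Lambda\supset B^+$. For every permutation $\sigma$ of $B$,
$$
d_\Lambda(\sigma)^2\le CK^4\sum_{y,z\in B^+}q(z-y)\,d_\Lambda(y,z)^2 .
$$
The same bound holds for the squared distance on $\Lambda$ between $\mu$ and the average of its images under the permutations of $B$.
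\end{lemma}

\no\textbf{Proof:} The permutation $\sigma$ is a product of at most $2K^2$ transpositions of neighbours. Each of these is a product of a bounded number of transpositions along the steps of a translate of a fixed self-avoiding path from $0$ to $1$. For large $L$ these steps lie in $B^+$, and their rates are bounded below. The first assertion follows because $d_\Lambda(\sigma\sigma')\le d_\Lambda(\sigma)+d_\Lambda(\sigma')$, and the second follows by convexity. $\square$

\end{document}
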